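\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newtheorem{fact}{Fact}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Oh}{\mathcal{O}}

\begin{document}
\title{Computing Every Circuit with Unreliable Components at Redundancy $(\log S)^{o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many gates are needed to compute a Boolean function when every gate fails with a small constant probability. The classical construction turns a circuit of size $S$ into a reliable circuit of size $\Oh(S\log S)$. We show that $\Oh(L\log L)+S\cdot 2^{\Oh(\sqrt{\log\log S})}$ noisy gates suffice for every circuit with $L$ inputs, whatever its wiring and depth. The first term is necessary already for parity, and the factor in the second grows more slowly than every power of $\log S$. Logarithmic redundancy is therefore a cost of reading unprotected inputs, and not a cost per gate. The main step is a technique, ``DETOUR,'' that reliably applies an arbitrary permutation to encoded bits. It checks unreliable wires along cycles closed by products of permutations, compresses the resulting checks, and repeats. No noiseless encoder or decoder is used.
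\end{abstract}

\section{Introduction}\label{sec:intro}
A computer built from unreliable gates must spend some of them on controlling errors. Von Neumann~\cite{vN} proposed to replace each wire by a cable of copies and to restore the cable after every operation. As made rigorous in~\cite{DO,Pip}, this converts any circuit of size $S$ into a reliable circuit of size $\Oh(S\log S)$. For communication, coding replaces such a logarithmic factor by a constant. How much coding can do for computation is a basic question of the subject.

Yang, Grover and Kar~\cite{YGK} addressed this question for binary linear transformations. Their ENCODED technique precomputes a coded version of an $L\times K$ matrix and places noisy decoders between the stages of the computation. With a code of constant rate it uses $\Theta(LK)$ operations, within a constant factor of the naive noiseless algorithm. The technique relies on every partial sum lying in one fixed code. It does not apply to nonlinear functions, and it does not benefit when the matrix has a much smaller circuit.

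In this paper, we treat arbitrary circuits. We prove that a circuit with $L$ inputs and size $S$ can be computed reliably with
\begin{equation}\label{eq:main}
\Oh(L\log L)+S\cdot 2^{\Oh(\sqrt{\log\log S})}
\end{equation}
noisy gates (Theorem~\ref{thm:main}). For $S\ge L\log L$, the redundancy is $(\log S)^{o(1)}$. To our knowledge, no general bound better than $\Oh(S\log S)$ has been published.

The main obstacle is wiring. Identical operations on many bits can be applied to codewords, but a general circuit sends the bits of one codeword to unrelated places. Moving them through a switching network brings back the logarithmic factor. DETOUR moves each bit along a direct, unreliable wire and then checks the result.

Section~\ref{sec:model} gives the model and reduces noisy circuits to a more convenient model of encoded words. Section~\ref{sec:scheme} describes DETOUR. Section~\ref{sec:results} states the main results, analyzes DETOUR, shows how to repair the errors that it detects, and extends the result from permutations to all circuits.

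\subsection{Related Work}
A function of sensitivity $\sigma$ needs $\Omega(\sigma\log\sigma)$ noisy gates~\cite{PST,GG,RS}. This bound counts how often the inputs must be read, so it does not show that a logarithmic factor is paid throughout a long computation. In the other direction, Pippenger~\cite{Pip} obtained constant redundancy for almost all Boolean functions, which have exponential complexity.

Spielman~\cite{SpiFT} studied computation with encoded inputs and outputs, and raised the prospect of constant redundancy. His construction has exponentially small failure probability and polylogarithmic overhead. Our encoded words use his bivariate Reed--Solomon method, on blocks of polylogarithmic size. Related constructions for secure computation~\cite{DIK} and adversarial faults~\cite{ABGNV} handle general wiring by routing networks, which cost at least a logarithmic factor. Krishna and Z\'emor~\cite{KZ} showed that constant rate and growing distance are incompatible with constant-depth gadgets for targeted gates. Our gadgets are deep, so their result does not apply.

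Several ideas below have earlier sources. Products of permutations serve as redundant generators, as in the non-commutative codes of Chapman, Dinur and Lubotzky~\cite{CDL}. Those codes concern which subsets generate a group, whereas we must also carry data. Our counting argument resembles the analysis of expander codes~\cite{SS}, and our iteration follows the pattern of gap amplification~\cite{Din}. The repair step uses the point--line geometry of Wenger~\cite{Wen}. For sequential circuits we combine retrying, as in interactive coding~\cite{Sch}, with a recursion in the style of Pippenger and Fischer~\cite{PF}.

\section{System Model and Problem Formulation}\label{sec:model}

\subsection{Circuit Model}
An ordinary circuit has gates of fan-in at most two, and its \emph{size} is its number of inputs and gates. Logarithms are to base two.

\begin{definition}[Noisy circuit]
A noisy circuit has arbitrary Boolean gates of fan-in at most three. Each gate flips its output with probability at most $\epsilon$, independently of the others. Inputs and wires are noiseless, and fan-out is unrestricted.
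\end{definition}

This is the probabilistic gate model of~\cite{YGK}. Every gate is noisy, including those used for encoding and decoding.

\subsection{Problem Statement}
\begin{problem}\label{prob}
Given $f:\{0,1\}^L\to\{0,1\}^K$ and $p_{\rm tar}\in(0,1/2)$, minimize the number of gates in a noisy circuit such that, on every input, each output bit is wrong with probability at most $p_{\rm tar}$.
\end{problem}

We write $C_\epsilon(f)$ for this minimum and $C(f)$ for the ordinary circuit size. We regard $p_{\rm tar}$ as fixed, and implied constants may depend on it.

\subsection{Technical Preliminaries}
We use the following known results.

\begin{fact}[Repetition~\cite{Pip,Gacs}]\label{fact:rep}
For every sufficiently small $\theta>0$ there is $\epsilon_0>0$ such that the following holds for $\epsilon\le\epsilon_0$. Given a circuit of size $W$ and $t\ge\log W$, there is a noisy circuit with $\Oh(Wt)$ gates that delivers each output on a cable of $\Oh(t)$ wires. On every input, with probability at least $1-2^{-t}$, at most a fraction $\theta$ of each cable is wrong. A further $\Oh(t)$ gates turn such a cable into one wire that is wrong with probability at most $\theta$.\footnote{The last statement follows from the compressors of~\cite{Pip,Gacs}. These use $w$ majority circuits of constant size to turn $w$ wires with at most $\theta w$ errors into $w$ wires with at most $\theta w/8$ errors. Apply a compressor, keep half of its outputs, and repeat until one wire remains. A stage preserves the error fraction $\theta$ unless more than $\theta w/8$ of its majority circuits contain a fault. This has probability at most $2^w(\Oh(\epsilon))^{\max\{1,\theta w/8\}}$, and the sum over $w$ tends to zero with $\epsilon$.}
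\end{fact}

\begin{fact}[Codes]\label{fact:codes}
(a) Reed--Solomon codes of length $n=2^s$ over $\F_n$ can be encoded, and decoded up to half their distance, by circuits of size $n\log^{\Oh(1)}n$~\cite{Jus,SpiFT}.

(b) There is $\theta_0>0$ such that, for every $W$, some binary code of length $\Oh(W)$ encodes $W$ bits by a circuit of size $\Oh(W)$ and corrects a fraction $\theta_0$ of errors by a circuit of size $\Oh(W\log W)$~\cite{SpiLin}.
\end{fact}

\begin{fact}[Networks]\label{fact:net}
(a) Every permutation of $2^s$ positions is a product of $2s-1$ stages, each of which swaps some of the pairs $\{i,i\oplus2^j\}$ for a single $j$~\cite{Ben}.

(b) $W$ records can be sorted by $\Oh(\log^2W)$ layers of comparators~\cite{Bat}.
\end{fact}

Throughout, $S$ is larger than a suitable constant, and
\begin{equation}\label{eq:par}
d=\lceil\log S\rceil,\qquad m=2^{\lceil\sqrt{\log d}\,\rceil},\qquad \eta=2^{-m^c}.
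\end{equation}
The constant $c$ is fixed last. Our target overhead is $m^{\Oh(1)}$, which absorbs every power of $\log d$. Let $n$ be the power of two with $4d\le n<8d$, and put $b=(n/8)^2$.

\begin{definition}[Word circuit]
A word circuit operates on \emph{words} of $b$ bits and on \emph{loose} bits.
\begin{itemize}
\item \emph{Safe} instructions never fail. They produce a constant word, take the bitwise XOR or AND of two words, or permute a word by $i\mapsto i\oplus2^j$.
\item \emph{Risky} instructions unpack a word into loose bits, pack $b$ loose bits into a word, or apply a gate to loose bits. A failed instruction has an arbitrary output. Any $j$ specified risky instructions all fail with probability at most $\eta^j$.
\end{itemize}
A gate on loose bits has \emph{cost} one. Every other instruction has cost $b$.
\end{definition}

For any specified set of $Q\le1/(16\eta)$ risky instructions,
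\begin{equation}\label{eq:tail}
\Pr(\text{at least $d$ of them fail})\le(Q\eta)^d\le S^{-4}.
\end{equation}

\begin{lemma}\label{lem:word}
Let $\epsilon\le\epsilon_0$. A word circuit of cost $Q\le S^2$ can be implemented by $Q\,m^{\Oh(1)}$ noisy gates, outside an event of probability $\Oh(S^{-2})$. Any wire can serve as a loose input bit. A loose output bit can be placed on one wire with error probability at most $2\theta$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:word}.
\end{proof}

\begin{lemma}\label{lem:safe}
Safe instructions can apply any permutation to $W\ge b$ bits at cost $\Oh(W\log W)$. They can evaluate any circuit of size at most $W$ and depth $D$ at cost $\Oh(DW\log^2W)$.
\end{lemma}
\begin{proof}
Each stage in Fact~\ref{fact:net}(a) is a swap under a constant mask, and costs $\Oh(W)$. For the second claim, first reduce the fan-out to two, which multiplies the size by $\Oh(1)$ and the depth by $\Oh(\log W)$. Keep all gate values in words. For each layer, permute two copies of these values to align the operands, and apply bitwise operations under constant masks.
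\end{proof}

\section{DETOUR: Checking Wires Along Cycles}\label{sec:scheme}

\subsection{Registers, Transports and Links}
Let $V$ be a set of \emph{positions} whose size is a multiple of $b$. A \emph{register} is a map $x:V\to\{0,1\}$, stored in $|V|/b$ words. A \emph{pointwise} operation applies the same gate at every position. It is safe and costs $\Oh(|V|)$.

For a permutation $g$ of $V$, define $(gx)(v)=x(g^{-1}v)$. To \emph{transport} $x$ along $g$, we unpack $x$, wire the loose bits according to $g$, and pack them. This costs $2|V|$. Position $v$ is \emph{corrupted} in this transport if the instruction packing $v$, or the one unpacking $g^{-1}v$, fails. The output equals $gx$ at all other positions. One failure corrupts at most $b$ positions.

We also use registers with values in $\F_m^w$, stored as $w\log m$ binary registers.

\begin{definition}[Link]
A link $l$ of width $w$ consists of a permutation $g_l$, called its \emph{label}, and two registers $s_l,r_l:V\to\F_m^w$. Its \emph{discrepancy} is $\delta_l=r_l-g_ls_l$.
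\end{definition}

The discrepancy appears only in the analysis. We group links into blocks by means of the following lemma.

\begin{lemma}\label{lem:blocks}
There is $k_0\le m^{\Oh(\log d)}$ with the following property. For every multiple $k$ of $k_0$, a set of $k$ links can be arranged into $k$ \emph{blocks} so that:
\begin{enumerate}
\item each block has $m$ links, and each link lies in $m$ blocks;
\item for each set $A$ of fewer than $d$ links, there are at most $4|A|$ pairs $(P,l)$ in which $P$ is a block, $l\in A\cap P$, and $|A\cap P|\ge2$.
\end{enumerate}
\end{lemma}
\begin{proof}
See Appendix~\ref{app:blocks}.
\end{proof}

\subsection{A Multi-round Detection Scheme}\label{sec:rounds}
An \emph{instance} of DETOUR receives binary registers $x_i$ and has prescribed permutations $g_i$, for $1\le i\le k_0$. It transports $x_i$ along $g_i$ and obtains $y_i$. It then forms $k_0$ links of width $m/2$, with labels $g_i$ and registers $(x_i,0,\dots,0)$ and $(y_i,0,\dots,0)$. Finally it runs
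\[
J=\lceil2\log d/\log m\rceil\le2\log m+1
\]
rounds. A round starts with $k$ links of width $w$, arranged in blocks by Lemma~\ref{lem:blocks}, and has four steps.

\emph{Step 1: Split.} At each position, encode $s_l$ and $r_l$ with $2w/m$ interleaved copies of the $[m,m/2]$ Reed--Solomon code. This gives $m$ pieces of width $2w/m$. Assign one piece to each block $P\ni l$, and call the pieces $s_{l,P}$ and $r_{l,P}$. If $\delta_l(v)\ne0$, then $r_{l,P}-g_ls_{l,P}$ is nonzero at $v$ for at least $m/2$ blocks $P$.

\emph{Step 2: Close.} Order each block as $P=(l_1,\dots,l_m)$. Add a \emph{closing member} $*$ with label
\[
g_*=(g_{l_m}\cdots g_{l_1})^{-1}.
\]
The labels around the cycle $(l_1,\dots,l_m,*)$ compose to the identity.

\emph{Step 3: Test.} For each $P$ and each $i\in P$, transport $r_{i,P}$ successively along the other $m$ members of the cycle, beginning with the member after $i$. Compare the result with $s_{i,P}$, and raise an \emph{alarm} at every position where they differ. Write $\alpha^P_{i,l}$ and $\beta^P_{i,l}$ for the input and output of the transport along member $l$, and put $\alpha^P_{i,i}=\beta^P_{i,i}=0$.

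\emph{Step 4: Compress.} Let $\alpha^P_l=(\alpha^P_{i,l})_{i\in P}$ and $\beta^P_l=(\beta^P_{i,l})_{i\in P}$. These have width $2w$. For each link $l$, assign to the blocks $P\ni l$ the $m$ columns $H_{l,P}$ of an $8\times m$ Vandermonde matrix over $\F_m$. Any eight of these columns are independent. The \emph{successor} of $l$ is the link with label $g_l$ and registers
\begin{equation}\label{eq:succ}
\sum_{P\ni l}H_{l,P}\otimes\alpha^P_l,\qquad
\sum_{P\ni l}H_{l,P}\otimes\beta^P_l .
\end{equation}
The \emph{closing link} of $P$ has label $g_*$ and registers $\alpha^P_*,\beta^P_*$, padded with zeros. The next round receives the successors and the closing links. These are $2k$ links of width $16w$.

A round uses $kw\,m^{\Oh(1)}$ binary transports and pointwise operations. The total number $G$ of these in an instance therefore satisfies
\begin{equation}\label{eq:G}
G\le k_0\,32^Jm^{\Oh(1)}=k_0\,m^{\Oh(1)}.
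\end{equation}
Counting inverses, an instance has $\Delta=2^{J+1}k_0$ labels. We measure distances in the graph on $V$ that joins $v$ to $gv$ for every label $g$.

\subsection{Intuition underlying the Detours}
A wrong bit on one link disagrees with about $m/2$ detours, none of which uses that link. To silence all of their alarms, the noise must damage many other links or many closing members. Step~4 turns this damage into discrepancies for the next round. So the number of links that must be wrong grows by a power of $m$ in each round, while the amount of data grows only by a constant factor.

Compression is essential. Each link is crossed by about $m^2$ pieces, and passing all of them to the next round would cancel the gain. A short syndrome suffices because a small set of links shares few blocks. The choice of $m$ in~\eqref{eq:par} balances the factor $m^{\Oh(1)}$ against the factor $32^J$.

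\section{Main Results on Computing with Unreliable Components}\label{sec:results}

\begin{theorem}[Redundancy for Problem~\ref{prob}]\label{thm:main}
For every $p_{\rm tar}\in(0,1/2)$ there is $\epsilon_0>0$ such that the following holds for all $\epsilon\le\epsilon_0$. If $f$ has $L$ inputs and a circuit of size $S\ge4$, then
\[
C_\epsilon(f)\le\Oh(L\log L)+S\cdot2^{\Oh(\sqrt{\log\log S})}.
\]
\end{theorem}

Combining this with the sensitivity bound~\cite{GG,RS} and the trivial bound $C_\epsilon(f)\ge C(f)-L$ determines the noisy complexity up to a slowly growing factor.

\begin{corollary}
Fix $0<\epsilon\le\epsilon_0$. Let $f:\{0,1\}^L\to\{0,1\}$ have sensitivity $\Omega(L)$, and put $S=C(f)$. Then $C_\epsilon(f)$ is within a factor $2^{\Oh(\sqrt{\log\log S})}$ of $S+L\log L$. If $S\le L(\log L)^{1-\gamma}$ for a fixed $\gamma>0$, then $C_\epsilon(f)=\Theta(L\log L)$.
\end{corollary}

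\begin{remark}
Theorem~\ref{thm:main} applies to any algorithm for a binary linear transformation. An $L\times L$ transformation with a circuit of size $\Oh(L\log L)$ needs only $L(\log L)^{1+o(1)}$ noisy gates. Repetition gives $\Oh(L\log^2L)$, and ENCODED uses $\Theta(L^2)$ operations.
\end{remark}

The core of the proof is the following statement about wiring.

\begin{theorem}[Reliable permutation]\label{thm:perm}
Let $N$ be a multiple of $b$. Every permutation of $N$ bits held in words is computed by a word circuit of cost $Nm^{\Oh(1)}$. All outputs are correct outside an event of probability $Nm^{\Oh(1)}S^{-4}$.
\end{theorem}

\subsection{Analysis of DETOUR}
Put $d'=\lceil\log d\rceil$ and $R=Jmd'$, so that $R=m^{\Oh(1)}$.

\begin{proposition}[Local detection]\label{prop:detect}
The following statements hold in each instance.
\begin{enumerate}
\item Every alarm is within distance $m$ of a corrupted position.
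\item Suppose that no alarm is within distance $R$ of $v$, and that fewer than $d$ failed instructions corrupt a position within distance $R$ of $v$. Then $y_i(v)=(g_ix_i)(v)$ for every $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
In a given round, define the \emph{entries}
\[
e^P_{i,l}=\beta^P_{i,l}-g_l\alpha^P_{i,l}\quad(l\ne i),\qquad
e^P_{i,i}=r_{i,P}-g_is_{i,P}.
\]
Follow the test $(P,i)$ from a position $v_0$ through the members $l_{(1)},\dots,l_{(m)}$, visiting $v_h=g_{l_{(h)}}v_{h-1}$. Since the labels around the cycle compose to the identity, $v_m=g_i^{-1}v_0$. The difference tested at $v_m$ is therefore
\begin{equation}\label{eq:cycle}
e^P_{i,i}(v_0)+\sum_{h=1}^m e^P_{i,l_{(h)}}(v_h).
\end{equation}

An entry with $l\ne i$ can be nonzero only where its transport is corrupted. Since~\eqref{eq:succ} is linear and pointwise, a discrepancy can be nonzero only where a transport that produced the link is corrupted. Together with~\eqref{eq:cycle}, this proves the first claim.

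For the second claim, let $B_t$ be the ball of radius $t$ around $v$. Fix a round $j\in\{0,\dots,J-1\}$ and put $t_j=jmd'$. For $t\le t_{j+1}$, call a pair $(P,l)$ with $l\in P$ \emph{live at $t$} if some $e^P_{i,l}$ is nonzero somewhere in $B_t$. Define three sets:
\begin{itemize}
\item $A_t$, the links of this round that belong to a pair live at $t$;
\item $Z_t\subseteq A_t$, those whose discrepancy is nonzero somewhere in $B_t$;
\item $Y$, the links produced by this round whose discrepancy is nonzero somewhere in $B_{t_{j+1}}$.
\end{itemize}
Each link in $A_t$ is witnessed by a failed instruction that corrupts a position of $B_R$. The instruction belongs to a transport that produced the link, or to a transport along it in this round. Different links have different witnesses, so $|A_t|<d$. In the same way, $|Y|<d$.

We claim that
\begin{equation}\label{eq:grow}
|Y|\ge\sqrt m\,|Z_{t_j}|.
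\end{equation}
We may assume that $Z_{t_j}$ is nonempty. The sets $A_t$ increase with $t$, and their size cannot double $d'$ times. Hence there is $t\in\{t_j,t_j+m,\dots,t_{j+1}-m\}$ with $|A_{t+m}|\le2|A_t|$. Let $I$ be the number of pairs live at this $t$.

\subsubsection{Lower bound on $I$}
By Step~1, each link in $Z_t$ lies in at least $m/2$ live pairs.

Now let $l\in A_t\setminus Z_t$, and suppose that its successor is not in $Y$. At some position of $B_t$, the vectors $\beta^P_l-g_l\alpha^P_l$, for $P\ni l$, are not all zero. Their combination with the columns $H_{l,P}$ vanishes there, so more than eight of them are nonzero. Therefore
\begin{equation}\label{eq:low}
I\ge\tfrac m2|Z_t|+8\bigl(|A_t|-|Z_t|-|Y|\bigr).
\end{equation}

\subsubsection{Upper bound on $I$}
If $(P,l)$ is live at $t$, then some sum~\eqref{eq:cycle} has a nonzero term for member $l$ at a position of $B_t$. All positions in that sum lie in $B_{t+m}$. There is no alarm there, so the term for some other member is also nonzero.

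Thus either $P$ contains a second link of $A_{t+m}$, or the closing link of $P$ is in $Y$. Lemma~\ref{lem:blocks} bounds the number of pairs of the first kind. Each block contributes at most one of the remaining pairs. Hence
\begin{equation}\label{eq:up}
I\le4|A_{t+m}|+|Y|\le8|A_t|+|Y|.
\end{equation}

Combining~\eqref{eq:low} and~\eqref{eq:up} gives $(m/2-8)|Z_t|\le9|Y|$. Since $m$ is large and $Z_{t_j}\subseteq Z_t$, this proves~\eqref{eq:grow}.

The set $Y$ of round $j$ is the set $Z_{t_{j+1}}$ of round $j+1$. If some $y_i(v)$ were wrong, the set $Z_0$ of round zero would be nonempty. The last round would then have $|Y|\ge m^{J/2}\ge d$, a contradiction.
\end{proof}

\subsection{Reliable Transport of Sparse Data}
To repair an error, we must carry the alarm to the sender and then carry the correct bit to the receiver. Both signals are rare, so each can be sent along many routes with few collisions.

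Let $q$ be a prime larger than a suitable constant, and let $(\gamma_z)_{z\in\F_q^4}$ be permutations of $V$. An \emph{item} is a pair $(z,v)$. It holds a symbol in $\{\bot,0,1\}$, and it is \emph{active} if the symbol is not $\bot$. The task is to deliver this symbol to $(z,\gamma_zv)$.

A \emph{channel} consists of $\Oh(\log q)$ transports along one permutation. A \emph{slot} is a channel together with an output position. It is corrupted if that position is corrupted in one of the channel's transports.

\begin{proposition}[Sparse transport]\label{prop:sparse}
There is a word circuit of cost $q^4|V|\log^{\Oh(1)}q$ with the following property. Each item has a fixed \emph{relevant set} of at most $2q^4$ items and $q^5$ slots. Its symbol is delivered correctly whenever this set contains at most $q/5$ active items and corrupted slots in total.
\end{proposition}

\begin{proof}
Consider the lines in $\F_q^4$ with directions $u_\tau=(1,\tau,\tau^2,\tau^3)$, for $\tau\in\F_q$. Any four of these directions are independent. There are $q^4$ such lines, and $q$ of them pass through each point. Divide the points into \emph{layers} $0,\dots,q-1$ by their first coordinate. A line $\ell$ has one point $z_t$ in each layer $t$.

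\subsubsection{Routes}
Give each point $z$ two channels along $\gamma_z^{-1}$, one for a first sweep and one for a second. Give each line a closing channel along $\gamma_{z_0}\gamma_{z_1}\cdots\gamma_{z_{q-1}}$.

The \emph{route} of item $(z_t,v)$ along $\ell$ uses, in order,
\begin{itemize}
\item the first-sweep channels of $z_{t+1},\dots,z_{q-1}$;
\item the closing channel of $\ell$;
\item the second-sweep channels of $z_0,\dots,z_{t-1}$.
\end{itemize}
These permutations compose to $\gamma_{z_t}$, so the route ends at the correct position. It has $q$ slots and uses no channel of $z_t$. Each slot lies on at most $q^2$ routes.

\subsubsection{The circuit}
A message consists of the point $z$ of an item, a direction, and a bit. Such a message in a given slot determines its route. Contents that describe no route through the slot are discarded.

We process the first sweep layer by layer, then the closing channels, and then the second sweep. Each message requests the next slot on its route. A slot requested by several messages is left empty.

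Each active item starts one message on each of its $q$ routes. There is one exception: if more than $q$ items of a layer are active at the same position, none of them starts any. A destination outputs a bit if more than $q/2$ messages arrive with that bit, and outputs $\bot$ otherwise.

At a given position, each layer involves $\Oh(q^3)$ records, and the closing channels involve $\Oh(q^4)$. Selecting active items, detecting collisions, placing messages and counting votes are done by sorting these records. This takes $q^4\log^{\Oh(1)}q$ pointwise operations in all.

\subsubsection{Correctness}
Fix an item $(z,v)$. At most $q^4$ routes share a slot with one of its routes. Its relevant set consists of the items and slots of these routes, together with all items at position $v$. Under the hypothesis, the exception above does not apply to $(z,v)$.

Call one of its routes \emph{spoiled} if a slot on it is corrupted, or is requested by a message of another route. An unspoiled route delivers the item's bit if the item is active, and nothing otherwise. Every message is created by an active item or a corrupted slot on its own route. So each spoiled route can be charged to a member of the relevant set. We show that no member is charged more than twice.

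A corrupted slot lies on at most one of the $q$ routes of $(z,v)$. Any message that it creates stays on the channels of one line. If that line contains $z$, it meets the other lines through $z$ only at $z$, whose channels these routes do not use. If it does not contain $z$, it meets at most one line through $z$, because three directions are independent. So the slot spoils at most two routes.

Next consider another active item $(z',v')$. If $z'=z$, its routes either use different channels from those of $(z,v)$, or use the same channels at different positions. It then spoils nothing. If $z'\ne z$ and it spoils the route with direction $u_\tau$, then $z'-z$ is a combination of at most two directions in which $u_\tau$ has a nonzero coefficient. Such a representation is unique, because four directions are independent. So there are at most two such $\tau$.

At most $2q/5$ routes are spoiled, and each route delivers at most one message. The vote is therefore correct.
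\end{proof}

\subsection{Proof of Theorem~\ref{thm:perm}}
Choose
\[
\Lambda=2bG\Delta^{R+m+3},\qquad q\text{ prime},\quad 5d\Lambda\le q\le10d\Lambda.
\]
Put $M=\lfloor q^4/\Delta\rfloor$ and $k=Mk_0$. Since $R$ and $\log\Delta$ are $m^{\Oh(1)}$, so are $\log q$ and $\log k$. Fix $c$ in~\eqref{eq:par} so that $\eta\le q^{-7}$.

\subsubsection{Reduction to registers}
If $N\le kb$, Lemma~\ref{lem:safe} suffices. Otherwise pad the bits to an array indexed by $[k]\times V$, where $|V|$ is a multiple of $b$ and $k|V|\le2N$.

The permutation defines a $k$-regular bipartite multigraph between source positions and destination positions. Split it into $k$ perfect matchings $g_1,\dots,g_k$. The permutation then factors into three maps:
\begin{itemize}
\item a permutation of the $k$ bits at each position;
\item the map $(i,v)\mapsto(i,g_iv)$;
\item another permutation of the $k$ bits at each position.
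\end{itemize}
By Fact~\ref{fact:net}(a), the first and third take $\Oh(k\log k)$ pointwise operations, with the switch settings held in constant registers. It remains to compute $g_ix_i$ for $1\le i\le k$.

\subsubsection{Detection and repair}
Divide the $k$ registers among $M$ instances of DETOUR, and run them. Assign the $M\Delta$ labels of these instances to distinct points of $\F_q^4$. Unused points have only inactive items. In each instance, \emph{flag} the positions at which an alarm was raised.

Now apply Proposition~\ref{prop:sparse} $R+1$ times. Each time, an item is active if its position is flagged in its instance, and a position becomes flagged when it receives a bit. If these applications succeed, the flagged positions of an instance are exactly those within distance $R+1$ of an alarm.

Apply Proposition~\ref{prop:sparse} once more, sending $x_i(v)$ along $g_i$ from every flagged position $v$. The final value for index $i$ at position $u$ is the bit received there, or $y_i(u)$ if none is received.

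\subsubsection{Error probability analysis}
For each instance and position, at most $\Lambda$ instructions can corrupt the ball of radius $R$. By~\eqref{eq:tail}, we may assume that fewer than $d$ of them fail.

We show by induction that every sparse transport succeeds. Suppose that the earlier ones did. By Proposition~\ref{prop:detect}, an active item then lies within distance $R+m+1$ of a position corrupted during detection in its instance. A ball of this radius has at most $\Delta^{R+m+2}$ positions. Hence one failed instruction accounts for at most $\Lambda$ active items, and each item has at most $\Lambda$ instructions that can account for it. A failure during the sparse transport itself corrupts at most $b\le\Lambda$ slots.

For each item in each application, list the instructions that can account for a relevant item or corrupt a relevant slot. This is a fixed list of length
\[
2q^4\Lambda+\Oh(q^5\log q)\le q^6.
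\]
By~\eqref{eq:tail}, we may assume that fewer than $d$ of them fail. The relevant set then has at most $d\Lambda\le q/5$ active items and corrupted slots, so the item is delivered correctly. This completes the induction.

Every received bit is thus correct. If $y_i(u)$ is wrong, Proposition~\ref{prop:detect} gives an alarm within distance $R$ of $u$. Then $g_i^{-1}u$ is flagged, and the correct bit is received. We have used~\eqref{eq:tail} at most $(M+(R+2)q^4)|V|=Nm^{\Oh(1)}$ times.

\subsubsection{Computational complexity analysis}
By~\eqref{eq:G}, detection costs $\Oh(MG|V|)=Nm^{\Oh(1)}$. Since $q^4\le2M\Delta=2^{J+2}k$, the $R+2$ sparse transports also cost $Nm^{\Oh(1)}$. \hfill$\square$

\subsection{Evaluating Small Sequential Circuits}
A general circuit may offer no parallelism. We handle this by evaluating gates speculatively and checking them in batches. The hardware for retries must be shared between batches, since a separate reserve for every batch would cost too much.

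\begin{proposition}\label{prop:small}
A circuit of size $W\le d^5$, with inputs and outputs held in words, is evaluated by a word circuit of cost $(W+bd)\log^{\Oh(1)}d$. The result is correct whenever fewer than $d$ of its risky instructions fail.
\end{proposition}

\begin{proof}
Describe each gate by a record of $\Oh(\log d)$ bits. The record holds the gate's name, its type, its two operands, and its value if known. An operand is either a known bit or the name of an earlier gate in the list.

We define a procedure $E_h$ on lists of $2^hb$ gates in topological order. It evaluates an initial part of the list.

The procedure $E_0$ unpacks its list, evaluates it with loose gates, and packs the $b$ claimed values. It then checks safely that each claimed value agrees with the gate's operands. If all checks pass, it marks all $b$ gates as evaluated. Otherwise it marks none. Accepted values are always correct, and the checks pass if no risky instruction of this call fails.

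For $h\ge1$, the procedure $E_h$ performs the following steps twice.
\begin{enumerate}
\item Copy out the first $2^{h-1}b$ unevaluated gates.
\item Run $E_{h-1}$ on them.
\item Write back the accepted values, and replace each reference to an evaluated gate by its value.
\end{enumerate}
The first pass evaluates at most half of the list, so the second pass has enough gates. By induction, $E_h$ makes $2^h$ calls to $E_0$ and evaluates exactly $b$ gates for each call that passes.

Copying, looking up operands and writing back are done by sorting records and broadcasting within runs of equal names. These circuits have size $2^hb\log^{\Oh(1)}d$ and depth $\log^{\Oh(1)}d$. By Lemma~\ref{lem:safe}, they can be evaluated safely at cost $2^hb\log^{\Oh(1)}d$.

The loose evaluator inside $E_0$ is obtained from the same recursion, started from single gates and with no checks. It is an ordinary circuit of size $b\log^{\Oh(1)}d$. Thus $E_h$ costs $2^hb\log^{\Oh(1)}d$ in total.

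Take the least $h$ with $2^h\ge W/b+d$, and append dummy gates to fill the list. The initial list consists of constants and input bits, which are put in place by Lemma~\ref{lem:safe}. If fewer than $d$ instructions fail, at least $W/b$ calls pass, and every real gate is evaluated.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
For bounded $S$, use the original circuit with $\epsilon_0$ small. Otherwise take $\theta\le\min\{p_{\rm tar},\theta_0\}/4$ in Fact~\ref{fact:rep}. Increase $c$ if necessary so that~\eqref{eq:tail} applies to all risky instructions of a circuit from Proposition~\ref{prop:small}.

Reduce the fan-out to two, keeping the size $\Oh(S)$. List the vertices in topological order, with the inputs first. Cut the list into \emph{segments} of $B=bd^2$ vertices, padding so that the inputs fill whole segments. Note that $B=\Theta(d^4)$.

\subsubsection{Reading the inputs}
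Encode each input segment with the code of Fact~\ref{fact:codes}(b). Implement the encoder by Fact~\ref{fact:rep} with $t=4d$, ending in one wire for each code bit. This takes $\Oh(Bd)$ noisy gates.

Except with probability $S^{-4}$, all cables are good. Given this, the output wires are wrong independently, each with probability at most $\theta_0/4$. A Chernoff bound shows that at most a fraction $\theta_0/2$ are wrong, except with probability $S^{-4}$.

Pack these wires into words. By~\eqref{eq:tail}, we may assume that fewer than $d$ packing instructions fail. They damage at most $bd=B/d$ further bits. The decoder, evaluated by Proposition~\ref{prop:small}, therefore recovers the segment exactly.

The encoders use $\Oh((L+B)d)$ noisy gates in total. This is $\Oh(L\log L+S)$, as one sees by treating the cases $S\le L^2$ and $S>L^2$ separately.

\subsubsection{Connecting the segments}
Make the segments the leaves, in order, of a balanced binary tree of height $\Oh(d)$. Assign each wire between two segments to their lowest common ancestor.

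Each segment groups its incoming and outgoing wires by ancestor, and pads every group to a whole number of words. It thus handles $\Oh(B+bd)=\Oh(B)$ bits. We evaluate the segment, including this grouping, by Proposition~\ref{prop:small}.

Process the tree from left to right. When the left subtree of a node is complete, all wires assigned to that node have their values. One application of Theorem~\ref{thm:perm} rearranges the words emitted on the left into the words expected on the right, with zero padding as needed. Over all nodes, the number of bits permuted is $\Oh(S)$.

\subsubsection{Totals}
The word circuit has cost $S\,m^{\Oh(1)}$. A union bound shows that every segment and every permutation is correct, except with probability $\Oh(S^{-2})$. Lemma~\ref{lem:word} implements the word circuit with $S\,m^{\Oh(1)}$ noisy gates.

Finally, unpack the words that hold the outputs and place each output on one wire. Each output is wrong with probability at most
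\[
2\theta+\eta+\Oh(S^{-2})\le p_{\rm tar}.
\]
Since $m=2^{\Oh(\sqrt{\log\log S})}$, the theorem follows. \hfill$\square$

\begin{remark}[Encoded inputs and outputs]
Suppose that inputs are supplied, and outputs are returned, in the word representation of Appendix~\ref{app:word}. This representation depends only on $S$. The input encoders are then unnecessary. The same proof gives size $S\cdot2^{\Oh(\sqrt{\log\log S})}$, with all outputs simultaneously correct except with probability $\Oh(S^{-2})$.
\end{remark}

\section{Conclusions and Future Work}
Must reliability cost a logarithmic factor for every gate? It need not. Once the inputs have been read, every circuit can be protected at a redundancy smaller than every power of $\log S$.

We have not obtained constant redundancy. The bound $\Oh(S+L\log L)$ remains open, and we know no lower bound that excludes it. In our construction, the only factor beyond $(\log\log S)^{\Oh(1)}$ comes from the choice of $m$ and the constant growth in each round of DETOUR. A round with growth sufficiently close to one would be the natural next step.

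The result is asymptotic and concerns the number of gates. The constants are large, the depth is not preserved, and wires are free. It would be useful to know how much of the saving survives when delay, wire length or energy is charged.

\appendices
\section{Proof of Lemma~\ref{lem:word}}\label{app:word}

\subsection{Improved Gates}
Represent a bit by an odd number $\rho$ of wires, and \emph{define} its value to be their majority. Every such bundle has a definite value, even after a failure. A single wire can be used $\rho$ times to form a bundle.

To apply a gate, compute each of the $\rho$ output wires by a separate circuit from Fact~\ref{fact:rep}. This circuit takes the majorities of the input bundles and applies the gate to them. We may assume that it errs with probability at most $1/4$.

Conditioned on all earlier gates, the resulting \emph{improved gate} has the wrong value with probability at most $\eta_0=2^{-\Omega(\rho)}$. Conditioning in topological order shows that any $j$ improved gates all fail with probability at most $\eta_0^j$. Each uses $\Oh(\rho^3)$ noisy gates.

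Everything below is built from disjoint \emph{modules} of at most $n^3$ improved gates. A module fails if one of its gates does. Choose $\rho=m^{\Oh(1)}$ so that $n^3\eta_0\le\eta$. Then any $j$ modules all fail with probability at most $\eta^j$.

A \emph{stage} is a collection of $n$ modules. More than $n/16$ of them fail with probability at most
\[
2^n\eta^{n/16}\le2^{-n}\le S^{-4}.
\]
There will be $\Oh(S^2)$ stages. We exclude the event, of probability $\Oh(S^{-2})$, that this happens in any of them.

A loose bit is a bundle. One more application of Fact~\ref{fact:rep} puts its value on a single wire, with error probability at most $2\theta$.

\subsection{Safe Instructions}
Fix $T\subset\F_n$ with $|T|=n/8$, and index the bits of a word by $T\times T$. Interpolate them by a polynomial of degree less than $n/8$ in each variable. A \emph{representation} of the word is an $n\times n$ array that agrees with the table of this polynomial outside at most $n/16$ columns.

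Suppose that an array agrees, outside at most $n/8$ columns, with a polynomial of degree less than $n/4$ in each variable. We \emph{refresh} it in two stages.

In the first stage, one module for each row decodes the row, restricts it to $T$, and re-encodes it with degree less than $n/8$. It may also apply a fixed permutation of $T$, the same in every row. The result has at most $n/16$ wrong rows. The correct rows belong to a polynomial whose degree in the other variable is still less than $n/4$.

In the second stage, we do the same to the columns. Both stages are within the decoding radius $3n/8$. The output is a representation of the polynomial's values on $T\times T$, with rows and columns permuted as prescribed.

For XOR and AND, the row modules first take the entrywise sum or product of two representations. For a constant word, they output constants. The map $i\mapsto i\oplus2^j$ permutes the rows or the columns of $T\times T$. By Fact~\ref{fact:codes}(a), each safe instruction uses $b\log^{\Oh(1)}n$ improved gates.

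\subsection{Risky Instructions}
Unpacking is one module, which decodes the rows indexed by $T$. A gate on loose bits is one improved gate.

Packing must produce a valid representation even when it fails. One module first encodes the $b$ bits into an $n\times n$ array, and we say that the instruction fails if this module does. Two stages then test whether each row and each column has degree less than $n/8$. We \emph{accept} if at most $n/16$ row tests and at most $n/16$ column tests reject. If the encoder did not fail, we accept.

Whenever we accept, at most $n/8$ rows and $n/8$ columns are not codewords. Interpolate a bivariate polynomial through $n/8$ of the codeword rows. Every codeword column agrees with it on those rows, and hence everywhere. So the array satisfies the hypothesis for refreshing.

Each row module of the refresh computes the acceptance bit from the $2n$ test bits, and uses a zero row if that bit is zero. All modules that do not fail make the same decision. We obtain a representation of some array in $\F_n^{T\times T}$, which is the intended word unless the encoder failed.

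Finally, apply $x\mapsto x^{n-1}$ to this array by $\Oh(\log n)$ multiplications, refreshing after each. This fixes $0$ and $1$, and sends every other element to $1$. The result always represents a word, and the total is again $b\log^{\Oh(1)}n$ improved gates. \hfill$\square$

\section{Proof of Lemma~\ref{lem:blocks}}\label{app:blocks}
For all $m,g\ge3$, there is an $m$-regular graph of girth at least $g$ with $m^{\Oh(g)}$ vertices~\cite{ES}. Take $g=\lceil4\log d\rceil+5$, and let $k_0$ be the number of vertices. The bipartite double cover has girth at least $g$. Use disjoint copies of it as the incidence graph between links and blocks.

Given $A$, form a multigraph on $A$ as follows. For each block containing $j\ge2$ links of $A$, join these links by a path. The path has $j-1\ge j/2$ edges, so it suffices to show that the multigraph has at most $2|A|$ edges.

Otherwise, repeatedly deleting vertices of degree at most two leaves a nonempty subgraph of minimum degree at least three. This subgraph has a cycle of length at most $2\log d+2$, where parallel edges count as a cycle. The cycle uses at least two blocks. Merging consecutive edges from the same block gives a closed non-backtracking walk of length at most $4\log d+4$ in the incidence graph. This contradicts the girth. \hfill$\square$

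\begin{thebibliography}{99}
\bibitem{vN} J. von Neumann, ``Probabilistic logics and the synthesis of reliable organisms from unreliable components,'' in \emph{Automata Studies}, pp. 43--98, 1956.
\bibitem{DO} R. L. Dobrushin and S. I. Ortyukov, ``Upper bound on the redundancy of self-correcting arrangements of unreliable functional elements,'' \emph{Probl. Inf. Transm.}, vol. 13, no. 3, 1977.
\bibitem{Pip} N. Pippenger, ``On networks of noisy gates,'' in \emph{Proc. FOCS}, pp. 30--38, 1985.
\bibitem{YGK} Y. Yang, P. Grover, and S. Kar, ``Computing linear transformations with unreliable components,'' \emph{IEEE Trans. Inf. Theory}, vol. 63, no. 6, 2017. arXiv:1506.07234.
\bibitem{PST} N. Pippenger, G. Stamoulis, and J. Tsitsiklis, ``On a lower bound for the redundancy of reliable networks with noisy gates,'' \emph{IEEE Trans. Inf. Theory}, vol. 37, pp. 639--643, 1991.
\bibitem{GG} P. G\'acs and A. G\'al, ``Lower bounds for the complexity of reliable Boolean circuits with noisy gates,'' \emph{IEEE Trans. Inf. Theory}, vol. 40, no. 2, 1994.
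\bibitem{RS} R. Reischuk and B. Schmeltz, ``Reliable computation with noisy circuits and decision trees: A general $n\log n$ lower bound,'' in \emph{Proc. FOCS}, 1991.
\bibitem{SpiFT} D. A. Spielman, ``Highly fault-tolerant parallel computation,'' in \emph{Proc. FOCS}, pp. 154--163, 1996.
\bibitem{DIK} I. Damg{\aa}rd, Y. Ishai, and M. Kr{\o}igaard, ``Perfectly secure multiparty computation and the computational overhead of cryptography,'' in \emph{Proc. EUROCRYPT}, 2010.
\bibitem{ABGNV} A. Anshu, N. P. Breuckmann, L. Golowich, Q. T. Nguyen, and U. Vazirani, ``Classical adversarial fault-tolerance and PCPs,'' arXiv:2608.16860, 2026.
\bibitem{KZ} A. Krishna and G. Z\'emor, ``Tradeoffs on the volume of fault-tolerant circuits,'' arXiv:2510.03057, 2025.
\bibitem{CDL} M. Chapman, I. Dinur, and A. Lubotzky, ``Non-commutative error correcting codes and proper subgroup testing,'' arXiv:2406.17372, 2024.
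\bibitem{SS} M. Sipser and D. A. Spielman, ``Expander codes,'' \emph{IEEE Trans. Inf. Theory}, vol. 42, no. 6, 1996.
\bibitem{Din} I. Dinur, ``The PCP theorem by gap amplification,'' \emph{J. ACM}, vol. 54, no. 3, 2007.
\bibitem{Wen} R. Wenger, ``Extremal graphs with no $C^4$'s, $C^6$'s, or $C^{10}$'s,'' \emph{J. Combin. Theory Ser. B}, vol. 52, 1991.
\bibitem{Sch} L. J. Schulman, ``Communication on noisy channels: A coding theorem for computation,'' in \emph{Proc. FOCS}, 1992.
\bibitem{PF} N. Pippenger and M. J. Fischer, ``Relations among complexity measures,'' \emph{J. ACM}, vol. 26, no. 2, 1979.
\bibitem{Gacs} P. G\'acs, ``Reliable computation,'' in \emph{Algorithms of Informatics}, A. Iv\'anyi, Ed., 2007.
\bibitem{Jus} J. Justesen, ``On the complexity of decoding Reed--Solomon codes,'' \emph{IEEE Trans. Inf. Theory}, vol. 22, no. 2, 1976.
\bibitem{SpiLin} D. A. Spielman, ``Linear-time encodable and decodable error-correcting codes,'' \emph{IEEE Trans. Inf. Theory}, vol. 42, no. 6, 1996.
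\bibitem{Ben} V. E. Bene\v{s}, \emph{Mathematical Theory of Connecting Networks and Telephone Traffic}. Academic Press, 1965.
\bibitem{Bat} K. E. Batcher, ``Sorting networks and their applications,'' in \emph{Proc. AFIPS Spring Joint Comput. Conf.}, 1968.
\bibitem{ES} P. Erd\H{o}s and H. Sachs, ``Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl,'' \emph{Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg}, vol. 12, 1963.
\end{thebibliography}
\end{document}
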